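\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}{Remark}[section]
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\renewcommand{\P}{\mathbb P}
\newcommand{\ND}{\mathcal N}
\newcommand{\SG}{\mathrm{SG}}
\newcommand{\MI}{\mathsf I}
\newcommand{\Ind}{\mathbf 1}
\newcommand{\eps}{\varepsilon}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\DeclareMathOperator{\rk}{rank}
\DeclareMathOperator{\Cov}{Cov}
\DeclareMathOperator{\sign}{sign}

\title{The Optimal Rate of Strong Gaussian Approximation\\ for Sums of Sub-Gaussian Vectors}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We couple a normalized sum of $n$ independent sub-Gaussian vectors in $\R^p$ with a Gaussian vector so that, with probability $1-e^{-t}$, their distance is $O((\sqrt{pt}+t)/\sqrt n)$. The corresponding Wasserstein bound is optimal jointly in the sample size, the dimension and the order of the distance. The best earlier rate for this class was $p/\sqrt n$. The summands may be discrete, may have dependent coordinates and need not be identically distributed. As a consequence, the central limit theorem holds uniformly over convex sets when $p=o(n^{2/3})$.
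\end{abstract}

\section{Introduction}

A strong Gaussian approximation places a sum $\xi=\sum_{i=1}^n\xi_i$ of independent centered vectors in $\R^p$ on one probability space with a Gaussian vector $\gamma$ of the same covariance, and bounds $|\xi-\gamma|$. Its usefulness depends on how the bound grows with $p$. Suppose for now that $\Cov\xi=I_p$ and that the vectors $\sqrt n\,\xi_i$ are sub-Gaussian with a fixed constant. Buzun, Shvetsov and Dylov \cite{BSD} obtained
\begin{equation}\label{bsd}
\P\left(|\xi-\gamma|>C\,\frac{p\log^{3/2}(np)+p^{3/2}\log(np)\log(2n)}{\sqrt n}\;e^{t/\log(np)}\right)\le e^{-t}.
\end{equation}
In mean square more is known. Sharpening a theorem of Bonis \cite{Bonis}, Fang, Su, Wang and Wang \cite{FSWW} bounded the quadratic Wasserstein distance by
\begin{equation}\label{fsww}
W_2(\xi,\gamma)\le C\Big(\sum_{i=1}^n\E|\xi_i|^4\Big)^{1/2}\asymp\frac{p}{\sqrt n}.
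\end{equation}
This is sharp under a fourth-moment assumption \cite{Zhai}, but the extremal example is not uniformly sub-Gaussian. For independent coordinates the rate is $\sqrt{p/n}$. The gap is substantial: \eqref{fsww} improves on the independent coupling only when $n$ exceeds $p$.

We close this gap. Under the hypothesis of \cite{BSD}, we construct a coupling such that
\[
\P\left(|\xi-\gamma|>C\,\frac{\sqrt{pt}+t}{\sqrt n}\right)\le e^{-t}\qquad\text{for all }t\ge1,
\]
and we show that both terms are needed. Thus dependence between the coordinates of sub-Gaussian summands does not worsen the rate $\sqrt{p/n}$, even by a logarithm.

\paragraph{Related work.}
For $p=1$, Wasserstein bounds of order $n^{-1/2}$ are due to Rio \cite{Rio} and Bobkov \cite{Bobkov}. Fang and Koike \cite{FK23} tracked the dependence on the order of the distance. For vectors with $|\sqrt n\,\xi_i|\le\beta$, the rate $\beta\sqrt{p/n}$ was obtained up to logarithms in \cite{Zhai,EMZ} and without them in \cite{FSWW}; see also \cite{Ruan}. In the isotropic case $\beta\ge\sqrt p$, so these bounds are again at least $p/\sqrt n$. Approximations of the whole sequence of partial sums, with much higher powers of $p$, are surveyed in \cite{Zaitsev}.

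The rate $\sqrt{p/n}$ was known under regularity assumptions. Courtade, Fathi and Pananjady \cite{CFP} proved it under a Poincar\'e inequality, and log-concave summands are treated in \cite{EMZ,FK24}. These assumptions exclude discrete laws. For a fixed law and $n\to\infty$, Bonis \cite{Bonis24} bounded the leading term through the third-moment tensor and a lattice parameter. Lemma \ref{third} below shows that the norm of this tensor is $O(\sqrt p)$ for every sub-Gaussian law.

Over convex sets, Bentkus \cite{Bentkus} proved the rate $p^{7/4}/\sqrt n$. Ling \cite{Ling} lowered the exponent to $3/2$, and Zhilova \cite{Zhilova} obtained a bound linear in $p$ under fourth moments. For sub-Gaussian summands we get the exponent $3/4$, up to a logarithm.

\section{Main result}

We write $|\cdot|$ for the Euclidean or Hilbert--Schmidt norm, $\|\cdot\|$ for the operator norm, and $\|U\|_L=(\E|U|^L)^{1/L}$. The distance $W_L(\xi,\gamma)$ is the infimum of $\|\xi-\gamma\|_L$ over couplings. The letters $C,c$ denote positive absolute constants. For $0<g\le\infty$, write $U\in\SG(g)$ if
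\[
\log\E e^{\ip\theta U}\le|\theta|^2/2\qquad\text{whenever }|\theta|\le g .
\]
Let $\xi_1,\dots,\xi_n$ be independent centered vectors in $\R^p$ whose sum $\xi$ has an invertible covariance matrix $\Sigma$.

\begin{theorem}\label{main}
Suppose that $\frac{\sqrt n}{\nu_0}\Sigma^{-1/2}\xi_i\in\SG(\sqrt p)$ for every $i$. Then there is a coupling of $\xi$ with $\gamma\sim\ND(0,\Sigma)$ such that, for all $L\ge2$,
\begin{equation}\label{mainL}
\big\|\Sigma^{-1/2}(\xi-\gamma)\big\|_L\le C\nu_0^3\,\frac{\sqrt{pL}+L}{\sqrt n}.
\end{equation}
In particular, for all $t\ge1$,
\[
\P\left(|\xi-\gamma|>C\nu_0^3\|\Sigma\|^{1/2}\,\frac{\sqrt{pt}+t}{\sqrt n}\right)\le e^{-t}.
\]
\end{theorem}

\begin{theorem}\label{lower}
For all $p\ge1$ and $2\le L\le n$ there are i.i.d.\ vectors $\xi_i$ with $\Sigma=I_p$ and $\frac{\sqrt n}2\xi_i\in\SG(\infty)$ such that
\[
W_L(\xi,\gamma)\ge c\,\frac{\sqrt{pL}+L}{\sqrt n}.
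\]
\end{theorem}

\noindent\emph{Summary of the proof:} Rescale the sum to $S=\sum X_i$, with covariance $\sigma^2I_p$ and $\sigma^2\asymp n$. Let $B$ be an independent Brownian motion.
\begin{itemize}
\item As in \cite{OV,LNP,Bonis,BSD}, the coupling error is bounded by an integral of
\[
\Theta(s)=\big\|\E[S-\sigma^2B_s/s\mid S+B_s]\big\|_L .
\]
\item Inside the conditional expectation we replace each $X_i$ by its posterior mean given $X_i$ plus a piece of the noise. By an information inequality, this vector is much shorter than $X_i$. Repeating the replacement shortens the remainder again (Lemma \ref{contract}).
\item The leading term that is left is quadratic in $B_s$. Its coefficients are third moments of sub-Gaussian vectors, which we bound by $C\sqrt p$ (Lemma \ref{third}).
\item This gives $\Theta(s)\le Cn(\sqrt{pL}+L)/s$, whose integral loses a logarithm. Feeding this bound back into the quadratic term (Lemma \ref{mix}) removes the loss.
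\end{itemize}

\begin{remark}
The main theorem of \cite{BSD} assumes $\SG(g)$ with $0.3g\ge\sqrt p$ and has the same factor $\nu_0^3$. Theorem \ref{main} therefore improves it by a factor of order at least $p\log(2n)$ for every $t\ge1$. We do not claim that the power of $\nu_0$ is optimal.
\end{remark}

\section{Approximation in probability}

Fix $L\ge2$ and put
\[
D=p+L,\qquad R=\sqrt{LD}\le\sqrt{pL}+L .
\]
The letters $z,w$, with or without indices, denote standard Gaussian vectors. A vector in $\SG(g)$ is centered and has covariance at most the identity. The class $\SG(g)$ is closed under conditional expectations, convex combinations, sign changes and orthogonal projections.

We use two standard inequalities, for $W\ge0$ and for independent centered vectors $U_i$:
\begin{equation}\label{basic}
\|W\|_L\le C(L+\log\E e^W),\qquad
\Big\|\sum U_i\Big\|_L\le C\sqrt L\Big(\sum\|U_i\|_L^2\Big)^{1/2}.
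\end{equation}
Suppose that $U\in\R^p$, $v\ge1$, and $\log\E e^{\ip\theta U}\le v|\theta|^2/2$ for $|\theta|\le\sqrt p$. A $\frac12$-net of the sphere gives
\begin{equation}\label{net}
\E e^{a|U|/2}\le5^pe^{va^2/2}\quad(0\le a\le\sqrt p),\qquad \|U\|_L\le C(\sqrt{vD}+L).
\end{equation}
The second bound follows from the first with $a=\min(\sqrt{D/v},\sqrt p)$. Taking $a=\sqrt p$, we get for $U\in\SG(\sqrt p)$ and $b\ge1$
\begin{equation}\label{tail}
\E\, e^{\sqrt p|U|/4}\,\Ind\{|U|>20b\sqrt p\}\le e^{3p-5bp}\le e^{-2bp}.
\end{equation}
Bessel's inequality will be used in the following form: if $\E\ip MN^2\le K^2|M|^2$ for all deterministic $M$, then $|\E\,U\otimes N|\le K\|U\|_2$. Finally, if $(U,V)$ is independent of $W$, then
\begin{equation}\label{proj}
\E[U\mid V+W]=\E\big[\E[U\mid V]\bigm|V+W\big].
\end{equation}

\subsection{Transport inequality}

The first lemma is the Otto--Villani bound \cite{OV,LNP}, stated for a single coupling.

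\begin{lemma}\label{transport}
Let $S$ have finite moments of all orders, let $\sigma>0$, and let $B$ be an independent standard Brownian motion in $\R^p$. The function
\[
\Theta(s)=\big\|\E[S-\sigma^2B_s/s\mid S+B_s]\big\|_L
\]
is non-increasing. There is a coupling of $S$ with $Z\sim\ND(0,I_p)$, not depending on $L$, such that
\[
\|S-\sigma Z\|_L\le\int_0^\infty\frac{\sigma\,\Theta(s)}{2(\sigma^2+s)^{3/2}}\,ds\le\frac1{\sigma^2}\int_0^n\Theta(s)\,ds+\Theta(n).
\]
\end{lemma}

\begin{proof}
Monotonicity follows from \eqref{proj} and the identity $\E[B_t/t\mid S,B_s]=B_s/s$ for $t<s$.

Let $V_\phi=S\cos\phi+\sigma z\sin\phi$ for $0\le\phi\le\pi/2$, with $z$ independent of $S$. The laws of $V_\phi$ solve the continuity equation with the square-integrable velocity $v_\phi(x)=\E[\dot V_\phi\mid V_\phi=x]$. By the superposition principle \cite[Theorem 8.2.1]{AGS}, they are the marginals of a random absolutely continuous curve satisfying $\dot x_\phi=v_\phi(x_\phi)$. Its endpoints give the coupling. We have $\|v_\phi(V_\phi)\|_L=\Theta(\sigma^2\tan^2\phi)\sin\phi$, so Minkowski's inequality and the substitution $s=\sigma^2\tan^2\phi$ give the first bound. The weight in that integral is at most $\sigma^{-2}$ and has total mass one, which gives the second.
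\end{proof}

\subsection{Information bounds}

Let $\MI$ denote mutual information. For $U\in\SG(\infty)$, any $Y$, and $z$ independent of $X$,
\begin{equation}\label{info}
\E\big|\E[U\mid Y]\big|^2\le2\,\MI(U;Y),\qquad \MI(X;X+\sqrt t\,z)\le\frac{\E|X|^2}{2t}.
\end{equation}
The first inequality is the Donsker--Varadhan formula applied to linear functions. The second is the usual capacity bound for the Gaussian channel. We also need the identity of Guo, Shamai and Verd\'u \cite{GSV}: for square-integrable $X$ and $Y_u=\sqrt u\,X+z$,
\begin{equation}\label{immse}
\MI(X;Y_u)=\frac12\int_0^u\E\big|X-\E[X\mid Y_v]\big|^2\,dv .
\end{equation}

The next lemma is a strong data processing inequality with an additive error. See \cite{KO} for such inequalities along the heat flow without the error term.

\begin{lemma}\label{contract}
Let $X\in\R^p$ and $r=r(X)$ both belong to $\SG(\infty)$. Then for $t>0$
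\[
\E\big|\E[r\mid X+\sqrt t\,z]\big|^2\le\frac{2\,\E|r|^2}t+\frac p{t^2}.
\]
\end{lemma}

\begin{proof}
Put $V=r+z'$ with $z'$ independent of $(X,z)$, and $u=1/t$. Since $V$ and $Y_u$ are independent given $X$, we have $\MI(V;Y_u)=\MI(X;Y_u)-\MI(X;Y_u\mid V)$. Apply \eqref{immse} to both terms, and then \eqref{info}:
\[
\MI(V;Y_u)\le\frac12\int_0^u\E\big|\E[X\mid Y_v,V]\big|^2dv
\le\int_0^u\MI(X;Y_v,V)\,dv\le\int_0^u\frac{vp+\E|r|^2}2\,dv .
\]
Now $V/\sqrt2\in\SG(\infty)$ and $\E[V\mid Y_u]=\E[r\mid Y_u]$. By \eqref{info}, the quantity to be bounded is at most $4\,\MI(V;Y_u)$.
\end{proof}

The following bound was suggested by the convex comparison theorem of van Handel \cite{vH} and the coupling of Hua, Song and Tudose \cite{HST}. The proof uses neither. The vectors in it may be arbitrarily dependent.

\begin{lemma}\label{third}
\textup{(a)} If $U_1,U_2,U_3\in\SG(\infty)$, then
\[
|\E\,U_1\otimes U_2\otimes U_3|\le30\max(\|U_2\|_2,\|U_3\|_2).
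\]
\textup{(b)} If $U,V\in\SG(\sqrt p)$ take values in $\R^p$ and $P$ is an orthogonal projector, then
\[
|\E\,U\otimes PV\otimes PV|\le C\|PV\|_2 .
\]
\end{lemma}

\begin{proof}
(a) Suppose that $\|U_2\|_2,\|U_3\|_2\le a$. With new independent Gaussian vectors $z_2,z_3$, put
\[
Y_k=U_k+\sqrt8\,z_k,\qquad U_1^*=\E[U_1\mid Y_2,Y_3],\qquad N=Y_2\otimes Y_3-U_2\otimes U_3 .
\]
Then $U_1^*\in\SG(\infty)$. By \eqref{info} and data processing, $\E|U_1^*|^2\le2\,\MI(U_2,U_3;Y_2,Y_3)\le a^2/4$. Moreover,
\[
\E\,U_1\otimes U_2\otimes U_3=\E\,U_1^*\otimes Y_2\otimes Y_3=\E\,U_1^*\otimes U_2\otimes U_3+\E\,U_1^*\otimes N .
\]
The three terms of $N=\sqrt8\,z_2\otimes U_3+\sqrt8\,U_2\otimes z_3+8z_2\otimes z_3$ are uncorrelated, so $\E\ip MN^2\le80|M|^2$. Bessel's inequality gives $|\E\,U_1^*\otimes N|\le5a$.

Thus, at a cost of $5a$, we have replaced $U_1$ by a vector in $\SG(\infty)$ with $\|U_1^*\|_2\le a/2$. Do the same to $U_2$ and then to $U_3$. At a total cost of $15a$, all three norms are now at most $a/2$. Repeat with $a/2,a/4,\dots$ The costs add up to $30a$. The remaining tensor tends to zero by H\"older's inequality, because fourth moments stay bounded.

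(b) Let $U'$ be $U\Ind\{|U|\le20\sqrt p\}$ minus its mean, and let $U''=U-U'$. Split $V$ in the same way. For $|\theta|\le\sqrt p/2$, symmetrization gives $\E e^{\ip\theta{U'}}\le\E\cosh(2\ip\theta U)\le e^{2|\theta|^2}$. For larger $\theta$ we have $\ip\theta{U'}\le80|\theta|^2$, since $|U'|\le40\sqrt p$. So $U'/13,V'/13\in\SG(\infty)$. Also $\|PV'\|_2,\|PV''\|_2\le\|PV\|_2$, and $\|U''\|_4,\|V''\|_4\le C/\sqrt p$ by \eqref{tail}.

Expand the tensor into eight terms. Part (a) bounds $\E\,U'\otimes PV'\otimes PV'$. In each other term, one of the last two factors can be chosen so that a doubly primed factor remains. Apply H\"older's inequality with exponent $2$ for the chosen factor and $4$ for the other two.
\end{proof}

We also need a pointwise bound. Let $X\in\R^p$ and $r=r(X)$ belong to $\SG(g)$. If $|\theta|\le g/2$ and $|y|/t\le g/2$, then
\begin{equation}\label{post}
\log\E\big[e^{\ip\theta r}\bigm|X+\sqrt t\,z=y\big]\le|\theta|^2+\kappa_t(y),\qquad\kappa_t(y)=\frac p{2t}+\frac{|y|^2}{t^2}.
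\end{equation}
Indeed, the posterior has density proportional to $\exp(\ip yx/t-|x|^2/2t)$ with respect to the law of $X$. The normalizing constant is at least $e^{-p/2t}$ by Jensen's inequality. The numerator is at most $\E e^{\ip\theta r+\ip yX/t}\le e^{|\theta|^2+|y|^2/t^2}$ by Cauchy--Schwarz.

\subsection{Moment inequalities}

The next two lemmas give the sharp dependence on $L$. The first is the elementary part of the theory of Gaussian chaos moments; compare \cite{Latala}. For a $k$-linear map $A:(\R^p)^k\to\R^p$, let $\|A\|$ be the supremum of $|A(v_1,\dots,v_k)|$ over unit vectors.

For a smooth $F:\R^p\to\R^p$ with bounded derivatives, let $F^{(k)}$ be its component of degree $k$ in the Hermite expansion. If $w_1,\dots,w_k$ are independent and $w=k^{-1/2}\sum w_l$, the standard decoupling formula reads
\begin{equation}\label{dec}
F^{(k)}(w)=\frac{k^{k/2}}{k!}\,\E[A(w_1,\dots,w_k)\mid w],\qquad A=\E\nabla^kF(z).
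\end{equation}

\begin{lemma}\label{chaos}
For every $k$-linear map $A$,
\begin{align}
\|A(w_1,\dots,w_k)\|_L&\le2^kL^{(k-1)/2}|A|+L^{k/2}\|A\|,\label{ch1}\\
\|A(w_1,\dots,w_k)\|_L&\le|A|+2^k\sqrt L\,D^{(k-1)/2}\|A\|.\label{ch2}
\end{align}
If $\|\ip\theta{\partial_vF(z)}\|_2\le\beta$ for all unit vectors $\theta,v$, then for $k\ge1$
\begin{equation}\label{ch3}
\|F^{(k)}(z)\|_L\le(4\sqrt L)^k\big(L^{-1/2}\|F(z)\|_2+\beta\big).
\end{equation}
\end{lemma}

\begin{proof}
For a seminorm $N$, Gaussian concentration gives $\|N(z)\|_L\le\E N(z)+\sqrt L\sup_{|v|=1}N(v)$. Apply this to $w_1,\dots,w_k$ in turn:
\[
\|A(w_1,\dots,w_k)\|_L\le\sum_{J\subset\{1,\dots,k\}}L^{|J|/2}\,\E\sup_{v_J}|A(v_J,w_{J^c})|,
\]
where the arguments in $J$ run over unit vectors. Each expectation is at most $|A|$ and at most $p^{(k-|J|)/2}\|A\|$. This proves \eqref{ch1} and \eqref{ch2}.

For $A$ in \eqref{dec}, Parseval's identity gives $|A|\le\sqrt{k!}\,\|F(z)\|_2$ and $\|A\|\le\sqrt{(k-1)!}\,\beta$. Now \eqref{ch3} follows from \eqref{ch1} and $k^k\le4^kk!$.
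\end{proof}

The second lemma reduces a strong moment to a square function and a weak moment. For single sums this reduction also appears in \cite[Lemma 3.1]{CS}.

\begin{lemma}\label{sums}
\textup{(a)} If $U_1,\dots,U_n\in\SG(\infty)$ are independent and $|U_i|\le\sqrt p$, then
\[
\Big\|\sum U_i\Big\|_L\le C\Big[\Big(\sum\E|U_i|^2\Big)^{1/2}+\sqrt{pL}+\sqrt{nL}\Big].
\]
\textup{(b)} Let $X_1,\dots,X_n,w_1,\dots,w_m$ be independent, with $m\ge L$. Suppose that $U_{il}=f_i(X_i,w_l)\in\SG(\infty)$ and $\E[U_{il}\mid X_i]=\E[U_{il}\mid w_l]=0$. Then
\[
\Big\|\frac1m\sum_{i,l}U_{il}\Big\|_L\le C\sqrt{nL}\,\Big(1+m^{-1/2}\max_{i,l}\|U_{il}\|_L\Big).
\]
\end{lemma}

\begin{proof}
We start with (b). Put $U=\sum U_{il}$ and $\omega=\sup_{|\theta|=1}\|\ip\theta U\|_L$. Let $U_{J,K}$ be the sum over $i\in J$, $l\in K$. Separating the pairs of terms that share an index, we get
\[
|U|^2\le\sum_i\Big|\sum_lU_{il}\Big|^2+\sum_l\Big|\sum_iU_{il}\Big|^2+16\operatorname*{Ave}_{J,K}\ip{U_{J,K}}{U_{J^c,K^c}},
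\]
where the average is over all subsets. The vectors $U_{J,K}$ and $U_{J^c,K^c}$ are independent, and each is a conditional expectation of $U$. So the $L$-norm of their product is at most $\omega\|U\|_L$. Take $L/2$-norms, and apply \eqref{basic} conditionally to each row and each column. This gives
\[
\|U\|_L\le C\sqrt{Lnm}\,\max\|U_{il}\|_L+16\omega .
\]

To bound $\omega$, fix a unit vector $\theta$ and put
\[
\zeta_{il}=\ip\theta{U_{il}},\qquad Q_{il}=1+\log\E[e^{\zeta_{il}^2/4}\mid w_l],\qquad Q_l=\frac1n\sum_iQ_{il}.
\]
By Jensen's inequality, $\E[e^{\zeta_{il}^2/(4Q_{il})}\mid w_l]\le e$. Given $w_1,\dots,w_m$, the sum $\sum_i\zeta_{il}$ therefore has independent centered sub-Gaussian terms, and its $L$-norm is at most $C\sqrt{LnQ_l}$. The $Q_l$ are independent and $\E e^{Q_l}\le4$, so $\|\sum Q_l\|_L\le Cm$ by \eqref{basic}. Summing over $l$ and using Cauchy--Schwarz gives $\omega\le Cm\sqrt{nL}$, which proves (b).

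For (a), the same argument with one index gives $\|\sum U_i\|_L\le\|\sum|U_i|^2\|_{L/2}^{1/2}+C\sqrt{nL}$. Since $\E e^{|U_i|^2/p}\le\exp(2\E|U_i|^2/p)$, the claim follows from \eqref{basic}.
\end{proof}

\subsection{Bounded summands}

In this subsection $s>0$ is fixed and $S$ is a sum independent of $B$. Put
\[
w=\frac{B_s}{\sqrt s},\qquad w'=\frac{B_{s/2}}{\sqrt{s/2}},\qquad w''=\frac{B_s-B_{s/2}}{\sqrt{s/2}},\qquad
\hat w=\E[w'\mid S+B_{s/2}],\qquad\delta=\frac{\|\hat w\|_L}{\sqrt D}.
\]
Then $\delta\le\sqrt2$, and $\delta>0$ because $\E\ip{\hat w}{S+B_{s/2}}>0$. We write $U\simeq V$ if $U$ and $V$ have the same conditional expectation given $S+B_s$. The next lemma says that if $S$ hides the noise, it also hides quadratic functions of the noise.

\begin{lemma}\label{mix}
Let $A$ be a symmetric bilinear map such that $|A(P\cdot,P\cdot)|\le\alpha\sqrt{\rk P}$ for all orthogonal projectors $P$. Then
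\[
\big\|\E[A(w',w'')\mid S+B_s]\big\|_L\le C\alpha R\sqrt\delta .
\]
\end{lemma}

\begin{proof}
Take $\alpha=1$, so that $|A|\le\sqrt p$ and $\|A\|\le\sqrt2$. The quadratic form $v\mapsto|A(v,\cdot)|^2$ has trace at most $p$. Let $P$ project onto its eigenspaces with eigenvalues above $L/\delta$, and let $P^\perp=I_p-P$. Then $\rk P\le p\delta/L$.

Since $A$ is symmetric and $w',w''$ are exchangeable given $(S,B_s)$,
\[
A(w',w'')\simeq A\big(P^\perp w',(I_p+P)w''\big)+A(Pw',Pw'').
\]
By \eqref{ch1}, the second term has $L$-norm at most $CL\sqrt{\rk P}\le CR\sqrt\delta$. In the first term, conditioning on $(S+B_{s/2},w'')$ replaces $w'$ by $\hat w$. Apply \eqref{ch1} with $k=1$, given $\hat w$. The resulting $L$-norm is at most $C(\sqrt{L/\delta}+\sqrt L)\|\hat w\|_L\le CR\sqrt\delta$.
\end{proof}

Put $\lambda_0=8^6$ and
\[
\eps(s)=\Big(\frac sn\Big)^{1/4}+\Big(\frac Ls\Big)^{1/18}+\min\Big(\frac sD,\frac Ds\Big)^{1/2}.
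\]
We will use that $\eps\le3$ on $[L,n]$ and that $\int_L^n\eps(s)\,ds/s\le26$.

\begin{theorem}\label{bounded}
Let $X_1,\dots,X_n\in\SG(\sqrt p)$ be independent vectors in $\R^p$, let $S=\sum X_i$ and $\Gamma=\Cov S$. Let $\lambda_0L\le s\le n$ and $\lambda=s/L$. Assume one of the following:
\begin{itemize}
\item[\textup{(I)}] $s\le D$ and $|X_i|\le\sqrt p/2$ for all $i$;
\item[\textup{(II)}] $s\ge D/2$ and $|X_i|\le\lambda\sqrt p$ for all $i$.
\end{itemize}
Then
\[
\big\|\E[S-\Gamma B_s/s\mid S+B_s]\big\|_L\le C\,\frac Rs\Big(n\,\eps(s)+\sqrt{n\|\Gamma\|\delta}\Big).
\]
\end{theorem}

\begin{proof}
Call a vector \emph{negligible} if its $L$-norm is at most $CnR\,\eps(s)/s$. Up to a constant, each of the following bounds on the norm is sufficient:
\begin{equation}\label{negl}
R\sqrt{\frac ns},\qquad\frac{nR}s\lambda^{-1/18},\qquad n\sqrt{\frac Ls}\ \text{ in case (I)},\qquad\frac{n\sqrt L\,D}{s^{3/2}}\ \text{ in case (II)}.
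\end{equation}

\emph{Step 1: one summand.} Let $X$ be one of the summands, let $r=r(X)\in\SG(\sqrt p)$ be a bounded vector in $\R^p$, and let $0<t\le s$. Define
\[
h(X,z)=\E[r\mid X+\sqrt t\,z],\qquad r^+(X)=\E[h\mid X],\qquad\Psi(z)=\E[h\mid z],
\]
and $\hat X=\E[X\mid X+\sqrt t\,z]$. The $k$-th derivative of $h$ in $z$ is $t^{-k/2}$ times the joint posterior cumulant of $r$ and $k$ copies of $X$. Hence $\E\Psi=0$ and
\[
\E\nabla\Psi=t^{-1/2}\,\E\,(r-r^+)X^\top,\qquad\E\nabla^2\Psi=t^{-1}T,\qquad T=\E\,(r-h)\otimes(X-\hat X)^{\otimes2}.
\]
We view $T$ as a symmetric bilinear map in its last two indices. With $\rho=\sqrt{t/s}$, formula \eqref{dec} gives
\begin{equation}\label{low}
\rho\Psi^{(1)}(w)+\rho^2\Psi^{(2)}(w)\simeq\E\big[(r-r^+)X^\top\big]\frac{B_s}s+\frac1sT(w',w'').
\end{equation}
Both $(r-h)/2$ and $(X-\hat X)/2$ lie in $\SG(\sqrt p)$. Lemma \ref{third} therefore gives $|T(P\cdot,P\cdot)|\le C\|PX\|_2$.

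In Steps 2 and 3 we show that
\begin{equation}\label{goal}
S-\Gamma B_s/s\simeq\frac1sA(w',w'')+\text{a negligible vector},
\end{equation}
where $A$ is a sum of such tensors $T$, at most two for each summand. Then
\[
|A(P\cdot,P\cdot)|\le C\sum_i\|PX_i\|_2\le C\sqrt{n\|\Gamma\|\rk P},
\]
and Lemma \ref{mix} completes the proof.

\medskip
\emph{Step 2: case (I).} Here $X_i\in\SG(\infty)$, because $\ip\theta{X_i}\le|\theta|^2/2$ for $|\theta|\ge\sqrt p$. We apply Step 1 twice, at the scales
\[
t_1=\lambda^{4/9},\qquad t_2=\lambda^{2/3}.
\]
Start from $r_{i0}=X_i$. For $j=1,2$, let $h_{ij},r_{ij},\Psi_{ij}$ be the functions $h,r^+,\Psi$ built from $X_i$, $r_{i,j-1}$ and $t_j$. All of them lie in $\SG(\infty)$ and are bounded by $\sqrt p/2$. By \eqref{info} and Lemma \ref{contract}, their $2$-norms are at most $a_j$, where
\[
a_1=\sqrt p\,\lambda^{-2/9},\qquad a_2=\sqrt{3p}\,\lambda^{-5/9}.
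\]
Optimizing \eqref{post} over $\theta$ gives $|h_{ij}|\le2\kappa_{t_j}(X_i+\sqrt{t_j}\,z)^{1/2}$, so $\|h_{ij}\|_L\le C\sqrt{D/t_j}$. The first derivative of $h_{ij}$ is $t_j^{-1/2}$ times a posterior covariance, so $\|\ip\theta{\partial_v\Psi_{ij}(z)}\|_2\le C/\sqrt{t_j}$ for unit vectors $\theta,v$.

Let $m_j=\lfloor s/t_j\rfloor\ge L$. Let $w_{j1},\dots,w_{jm_j}$ be the normalized increments of $B$ over disjoint subintervals of $[0,s]$ of length $t_j$. Put $f_{ij}=h_{ij}-r_{ij}-\Psi_{ij}$ and $\rho_j=\sqrt{t_j/s}$. By \eqref{proj} and Mehler's formula, for every $l$,
\[
r_{i,j-1}(X_i)\simeq h_{ij}(X_i,w_{jl})\simeq r_{ij}(X_i)+f_{ij}(X_i,w_{jl})+\sum_{k\ge1}\rho_j^k\Psi_{ij}^{(k)}(w).
\]
Average over $l$, sum over $i$ and $j$, and use \eqref{low}. We obtain \eqref{goal} with the remainder
\[
\sum_ir_{i2}(X_i)+\sum_j\frac1{m_j}\sum_{i,l}f_{ij}(X_i,w_{jl})-\sum_i\frac{\Delta_iw}{\sqrt s}+\sum_{i,j}\sum_{k\ge3}\rho_j^k\Psi_{ij}^{(k)}(w),
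\]
where $\Delta_i=\E\,r_{i2}X_i^\top$. We bound the $L$-norms of these four terms.

By Lemma \ref{sums}(a), the first is at most
\[
C(\sqrt n\,a_2+\sqrt{pL}+\sqrt{nL})\le C\big(R\sqrt{n/s}+n\sqrt{L/s}\big).
\]
Lemma \ref{sums}(b), applied to $f_{ij}/3$, bounds the second by $C\sqrt{nL}(1+\sqrt{D/s})$. This is at most the right side of the last display.

For the third, $\|\Delta_i\|\le1$, and $|\Delta_i|\le a_2$ by Bessel's inequality. So \eqref{ch1} gives
\[
\frac{\|\Delta_iw\|_L}{\sqrt s}\le\frac{2a_2+\sqrt L}{\sqrt s}\le C\frac Rs\lambda^{-1/18}+\sqrt{\frac Ls}.
\]

For the fourth, note that $4\rho_j\sqrt L=4\sqrt{t_j/\lambda}\le1/2$ and $t_j^{3/2}a_j\le\sqrt{3p}\,\lambda^{4/9}$. By \eqref{ch3},
\[
\sum_{k\ge3}\rho_j^k\|\Psi_{ij}^{(k)}(w)\|_L\le C\Big(\frac{t_j}\lambda\Big)^{3/2}\Big(\frac{a_j}{\sqrt L}+\frac1{\sqrt{t_j}}\Big)\le C\frac Rs\lambda^{-1/18}+C\sqrt{\frac Ls}.
\]
By \eqref{negl}, all four terms are negligible.

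\medskip
\emph{Step 3: case (II).} Apply Step 1 once, with $r=X_i$ and $t=s$. Put $F_i=\Psi_i-\Psi_i^{(1)}-\Psi_i^{(2)}$ and $\Delta_i=\E\,r_i^+X_i^\top=\E\,h_ih_i^\top$. Since $X_i\simeq h_i(X_i,w)$, we obtain \eqref{goal} with the remainder
\begin{equation}\label{rem2}
\sum_i\big(h_i(X_i,w)-\Psi_i(w)\big)-\sum_i\frac{\Delta_iw}{\sqrt s}+\sum_iF_i(w).
\end{equation}
Drop the index $i$. Let $V=X+\sqrt s\,w$ and $M=\sup_{|\theta|=1}\E[\ip\theta{X-h}^4\mid V]$. We claim that
\begin{equation}\label{hM}
\|h\|_L\le C\sqrt{D/s},\qquad\|M\|_L\le C .
\end{equation}
By \eqref{net}, $\|V\|_{8L}\le C\sqrt{sD}$, so $\kappa=\kappa_s(V)$ satisfies $\|\kappa\|_{4L}\le CD/s$. On the event $G=\{|V|\le s\sqrt p/2\}$, inequality \eqref{post} holds for $|\theta|\le1/2$. On $G$ it gives $|h|\le a+\kappa/a$ with $a=\sqrt{D/(8s)}$. Together with \eqref{basic}, it also gives $M\le C(1+\kappa)^4$.

Off $G$ we use $|X|\le\lambda\sqrt p$. The first bound in \eqref{net}, with $v=2s$ and $a=\sqrt p/8$, gives $\P(G^c)\le5^pe^{-sp/64}\le e^{-sp/128}$. Hence $(\lambda\sqrt p)^4\P(G^c)^{1/L}\le C/\lambda$, and \eqref{hM} follows.

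Given $w$, the first sum in \eqref{rem2} has independent centered terms. By \eqref{basic} and \eqref{hM}, its $L$-norm is at most $CR\sqrt{n/s}$. Next, $|\Delta|\le\E|h|^2\le CD/s$, so the second sum has $L$-norm at most $Cn\sqrt L\,Ds^{-3/2}$.

For the last sum we use Pisier's inequality \cite{Pisier}: $\|F(w)-\E F(w)\|_L\le\frac\pi2\|\partial_{w_1}F(w)\|_L$, with $w_1$ independent of $w$. Since $F$, $\nabla F$ and $\nabla^2F$ have mean zero, it can be applied three times. With Jensen's inequality this gives
\[
\|F(w)\|_L\le Cs^{-3/2}\|K_V(w_1,w_2,w_3)\|_L,
\]
where $K_V$ is the fourth cumulant tensor of $X$ given $V$. It equals the fourth central moment minus three products of covariances, so $\|K_V\|\le4M$. If $U,U'$ are independent samples from the centered posterior, then
\[
|\E\,U^{\otimes4}|^2=\E\ip U{U'}^4\le M\,\E|U|^4\le p^2M^2,\qquad|\Cov U|^2\le pM .
\]
Hence $|K_V|\le4pM$. Now \eqref{ch2} and \eqref{hM} give $\|F(w)\|_L\le C\sqrt L\,Ds^{-3/2}$. By \eqref{negl}, the remainder \eqref{rem2} is negligible.
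\end{proof}

\subsection{General case}

\begin{proof}[Proof of Theorem \ref{main}]
Put
\[
X_i=\frac{\sqrt n}{80\nu_0}\Sigma^{-1/2}\xi_i,\qquad S=\sum X_i,\qquad\sigma=\frac{\sqrt n}{80\nu_0}.
\]
Then $80X_i\in\SG(\sqrt p)$, $\Cov S=\sigma^2I_p$ and $\sigma^2\le n$. We first prove that
\begin{equation}\label{score}
\Theta(s)\le C\,\frac{nR}s\,\eps(s)\qquad\text{for }2\lambda_0L\le s\le n .
\end{equation}

\emph{Truncation.} Fix such an $s$. Let $b=1$ if $s\le D$, and $b=s/L$ otherwise. Put
\[
E_i=\{|X_i|>b\sqrt p/4\},\qquad\eta=e^{-2bp},\qquad\tilde X_i=\big(X_i-\E[X_i\mid E_i^c]\big)\Ind_{E_i^c}.
\]
By \eqref{tail}, $\E e^{20|X_i|}\Ind_{E_i}\le\eta\le e^{-2}$. Let $\mathcal F$ be generated by the vectors $X_i\Ind_{E_i}$. Given $\mathcal F$, the $\tilde X_i$ are independent, centered and bounded by $b\sqrt p/2$. They also lie in $\SG(\sqrt p)$. Indeed, $\P(E_i^c)^{-2}\le2$, so symmetrization with an independent copy $X_i'$ gives, for $|\theta|\le\sqrt p$,
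\[
\E[e^{\ip\theta{\tilde X_i}}\mid E_i^c]\le1+2\big(\E\cosh\ip\theta{X_i-X_i'}-1\big)\le e^{2|\theta|^2/80^2}.
\]
Hence Theorem \ref{bounded} applies to $\tilde S=\sum\tilde X_i$, given $\mathcal F$, at both times $u=s$ and $u=s/2$. The conditional covariance $\tilde\Gamma$ of $\tilde S$ satisfies $\|\tilde\Gamma\|\le2\sigma^2$.

The difference $S-\tilde S$ is $\mathcal F$-measurable. Conditioning on $E_i^c$ changes the mean and the covariance of $X_i$ by at most $C\eta$. So, with $N=\sum(1+|X_i|)\Ind_{E_i}$,
\[
|S-\tilde S|+\|\tilde\Gamma-\sigma^2I_p\|\le C(N+n\eta).
\]
Since $\log\E e^N\le en\eta$, inequality \eqref{basic} gives, for both values of $u$,
\[
\big\|(S-\sigma^2B_u/u)-(\tilde S-\tilde\Gamma B_u/u)\big\|_L\le C(L+n\eta)\big(1+\sqrt{D/s}\big)\le C\frac{nR}s\eps(s).
\]
To check the last step, note first that $L(1+\sqrt{D/s})\le2R$. If $s>D$, then $\eta\le C(L/s)^2$. If $s\le D$, then $p\ge D/2$, so $\eta\le e^{-D}$ and $\eta(1+\sqrt{D/s})\le\sqrt{L/s}$.

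\medskip
\emph{Removing the logarithm.} Define $\Theta^*(u)$ and $\delta^*$ like $\Theta(u)$ and $\delta$, with $\mathcal F$ added to the conditioning. At time $s/2$ we use Theorem \ref{bounded} with the trivial bounds $\delta\le\sqrt2$ and $\eps\le3$. At time $s$ we use it as stated, and average over $\mathcal F$ by Jensen's inequality. This gives
\[
\Theta^*(s/2)\le C\frac{nR}s,\qquad\Theta(s)\le\Theta^*(s)\le C\frac Rs\Big(n\,\eps(s)+\sqrt{n\sigma^2\delta^*}\Big).
\]
The vector $\sigma^2w'/\sqrt{s/2}$ is the difference of $S$ and $S-\sigma^2B_{s/2}/(s/2)$. Also $\|S\|_L\le C\sqrt{nD}$ by \eqref{net}. Therefore
\[
\sigma^2\delta^*\le\sqrt{\frac sD}\,\big(\|S\|_L+\Theta^*(s/2)\big)\le Cn\Big(\sqrt{\frac sn}+\sqrt{\frac Ls}\Big)\le Cn\,\eps(s)^2 .
\]
This proves \eqref{score}.

\medskip
\emph{Integration.} Take the coupling of Lemma \ref{transport}. Suppose first that $n\ge2\lambda_0L$. For $s\le2\lambda_0L$ we have
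\[
\Theta(s)\le\|S\|_L+\sigma^2\sqrt{2D/s}\le Cn\sqrt{D/s},
\]
and the integral of this bound over $[0,2\lambda_0L]$ is at most $CnR$. With \eqref{score} we get $\int_0^n\Theta\le CnR$ and $\Theta(n)\le CR$. Hence
\[
\|S-\sigma Z\|_L\le CnR/\sigma^2 .
\]
If $n<2\lambda_0L$, the same bound holds because $\|S\|_L+\sigma\|Z\|_L\le CR$ by \eqref{net}.

Put $\gamma=\Sigma^{1/2}Z$ and divide by $\sigma$ to obtain \eqref{mainL}. The tail bound is Markov's inequality with $L=\max(t,2)$.
\end{proof}

\section{Approximation in distribution}

Theorem \ref{main} gives a Berry--Esseen bound through Ball's estimate of Gaussian surface area \cite{Ball}. That estimate says that, for a convex set in $\R^p$, the points within distance $a$ of its boundary have standard Gaussian measure at most $Cp^{1/4}a$.

\begin{theorem}
Under the conditions of Theorem \ref{main}, put $\Delta=\nu_0^3\,p^{3/4}/\sqrt n$. Then
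\[
\sup_{\mathcal A\ \mathrm{convex\ Borel}}\big|\P(\xi\in\mathcal A)-\P(\gamma\in\mathcal A)\big|\le C\Delta\log(e+1/\Delta).
\]
For bounded $\nu_0$, the left side tends to zero whenever $p=o(n^{2/3})$.
\end{theorem}

\begin{proof}
We may assume that $\Sigma=I_p$. Let $t=\log(e+1/\Delta)$ and $a=C\nu_0^3\,t\sqrt{p/n}$. If exactly one of the coupled vectors lies in $\mathcal A$, then either $|\xi-\gamma|>a$, or $\gamma$ is within distance $a$ of the boundary of $\mathcal A$. These events have probabilities at most $e^{-t}\le\Delta$ and $Cp^{1/4}a\le C\Delta t$.
\end{proof}

\section{Extremal examples}

We now prove Theorem \ref{lower}. Differences between exponential moments give lower bounds on $W_L$ as follows.

\begin{lemma}\label{tilt}
Let $f$ be $2$-Lipschitz, let $a>0$, and write $\Lambda_U(a)=\log\E e^{af(U)}$. If $\Lambda_\xi(2a)-2\Lambda_\xi(a)\le KL$, then
\[
\Lambda_\xi(a)-\Lambda_\gamma(a)\le2e^Ka\,W_L(\xi,\gamma).
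\]
\end{lemma}

\begin{proof}
Let $q=e^{af(\xi)-\Lambda_\xi(a)}$, so that $\E q=1$. For any coupling, Jensen's inequality gives $\Lambda_\gamma(a)-\Lambda_\xi(a)\ge-2a\,\E\,q|\xi-\gamma|$. Apply H\"older's inequality and $\|q\|_{L/(L-1)}\le(\E q^2)^{1/L}\le e^K$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{lower}]
\emph{Lattice summands, for $L\le10$.} Let $\sqrt n\,\xi_i$ be uniform on $\{-1,1\}^p$. Then $\sqrt n\,\xi\in\mathbb Z^p$, so
\[
W_L^2\ge W_2^2\ge\frac pn\,\E\operatorname{dist}(\sqrt n\,\gamma_1,\mathbb Z)^2\ge\frac{cp}n .
\]

\emph{Skewed summands, for $L\ge p$.} Let the first coordinate of $\sqrt n\,\xi_i$ equal $2$ with probability $1/5$ and $-1/2$ otherwise. Let the other coordinates be independent standard Gaussians. Hoeffding's lemma gives $\sqrt n\,\xi_i/2\in\SG(\infty)$.

Take $f(x)=x_1$ and $a=c_0\sqrt L$, with a small absolute constant $c_0$. The third cumulant of the first coordinate is $3/2$, and $a/\sqrt n\le c_0$. Taylor's formula gives $\Lambda_\xi(a)-\Lambda_\gamma(a)\ge a^3/(8\sqrt n)$. Also $\Lambda_\xi(2a)\le8a^2$. By Lemma \ref{tilt}, $W_L\ge cL/\sqrt n$.

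\medskip
\emph{Summands with a random scale, for $10<L<p$.} Let
\[
\sqrt n\,\xi_i=\big(g_i,\sqrt{1+\sign g_i}\;G_i\big),
\]
where $g_i\in\R$ and $G_i\in\R^{p-1}$ are independent standard Gaussians. Then $\Sigma=I_p$ and $\sqrt n\,\xi_i/2\in\SG(\infty)$. The sum has the law of $(\bar g,\sqrt{1+v}\,G)$, where $\bar g=n^{-1/2}\sum g_i$, $v=n^{-1}\sum\sign g_i$, and $G$ is an independent standard Gaussian vector. Put $\mu=\E|G|\asymp\sqrt p$ and $f_0(x)=|(x_2,\dots,x_p)|-\mu$.

Rademacher averages satisfy $\|v\|_L\ge c\sqrt{L/n}$ for $L\le n$ \cite{Hitczenko}. By Jensen's inequality and Gaussian concentration,
\[
W_L\ge\|f_0(\xi)\|_L-\|f_0(\gamma)\|_L\ge\mu\|\sqrt{1+v}-1\|_L-C\sqrt L\ge c\sqrt{pL/n}-C\sqrt L .
\]
This is enough when $p\ge K_0n$, for a large absolute constant $K_0$.

Suppose that $p<K_0n$. Take $f(x)=x_1+f_0(x)$ and $a=\sqrt L$. The function $\psi(b)=\log\E e^{b|G|}$ is convex. For $b\ge0$ it satisfies $\psi'(b)\ge\mu$ and $\psi(b)\le b\mu+b^2/2$.

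Let $\E_a$ denote expectation when each $g_i$ has mean $a/\sqrt n\le1$. Then $m=\E_av$ lies between $0.68\,a/\sqrt n$ and $0.69$, so
\[
\E_a(v-v^2)\ge m(1-m)-\frac1n\ge\frac a{10\sqrt n}.
\]
Since $\sqrt{1+v}-1\ge(v-v^2)/2$, Jensen's inequality and the convexity of $\psi$ give
\[
\Lambda_\xi(a)-\Lambda_\gamma(a)=\log\E_ae^{\psi(a\sqrt{1+v})-\psi(a)}\ge a\psi'(a)\,\E_a(\sqrt{1+v}-1)\ge\frac{a^2\mu}{20\sqrt n}.
\]
In particular $\Lambda_\xi(a)\ge\Lambda_\gamma(a)\ge0$. On the other hand,
\[
\Lambda_\xi(2a)\le4a^2+\log\E e^{2a\bar g+a\mu v}\le8a^2+a^2\mu^2/n\le(8+K_0)L .
\]
Lemma \ref{tilt} now gives $W_L\ge c\sqrt{pL/n}$.
\end{proof}

\begin{thebibliography}{99}\small
\bibitem{AGS} L.~Ambrosio, N.~Gigli and G.~Savar\'e. \emph{Gradient Flows in Metric Spaces and in the Space of Probability Measures}, 2nd ed. Birkh\"auser, 2008.
\bibitem{Ball} K.~Ball. The reverse isoperimetric problem for Gaussian measure. \emph{Discrete Comput. Geom.} 10 (1993).
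\bibitem{Bentkus} V.~Bentkus. On the dependence of the Berry--Esseen bound on dimension. \emph{J. Statist. Plann. Inference} 113 (2003).
\bibitem{Bobkov} S.~Bobkov. Berry--Esseen bounds and Edgeworth expansions in the central limit theorem for transport distances. \emph{Probab. Theory Related Fields} 170 (2018).
\bibitem{Bonis} T.~Bonis. Stein's method for normal approximation in Wasserstein distances with application to the multivariate central limit theorem. \emph{Probab. Theory Related Fields} 178 (2020).
\bibitem{Bonis24} T.~Bonis. Improved rates of convergence for the multivariate central limit theorem in Wasserstein distance. \emph{Electron. J. Probab.} 29 (2024).
\bibitem{BSD} N.~Buzun, N.~Shvetsov and D.~V.~Dylov. Strong Gaussian approximation for the sum of random vectors. arXiv:2106.05890; \emph{COLT 2022}, PMLR 178.
\bibitem{CS} J.~Chen and D.~Sanz-Alonso. Sharp Frobenius-norm concentration for sample moment tensors. arXiv:2608.11084.
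\bibitem{CFP} T.~Courtade, M.~Fathi and A.~Pananjady. Existence of Stein kernels under a spectral gap, and discrepancy bounds. \emph{Ann. Inst. Henri Poincar\'e Probab. Stat.} 55 (2019).
\bibitem{EMZ} R.~Eldan, D.~Mikulincer and A.~Zhai. The CLT in high dimensions: quantitative bounds via martingale embedding. \emph{Ann. Probab.} 48 (2020).
\bibitem{FK23} X.~Fang and Y.~Koike. From $p$-Wasserstein bounds to moderate deviations. \emph{Electron. J. Probab.} 28 (2023).
\bibitem{FK24} X.~Fang and Y.~Koike. Sharp high-dimensional central limit theorems for log-concave distributions. \emph{Ann. Inst. Henri Poincar\'e Probab. Stat.} 60 (2024).
\bibitem{FSWW} X.~Fang, Z.-Y.~Su, J.~Wang and X.~Wang. Sharp fourth-moment Wasserstein CLT bounds. arXiv:2610.35354.
\bibitem{GSV} D.~Guo, S.~Shamai and S.~Verd\'u. Mutual information and minimum mean-square error in Gaussian channels. \emph{IEEE Trans. Inform. Theory} 51 (2005).
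\bibitem{vH} R.~van Handel. On the subgaussian comparison theorem. Preprint, 2025.
\bibitem{Hitczenko} P.~Hitczenko. Domination inequality for martingale transforms of a Rademacher sequence. \emph{Israel J. Math.} 84 (1993).
\bibitem{HST} D.~Hua, A.~Song and S.~Tudose. On Talagrand's convexity conjecture. Preprint, 2026.
\bibitem{KO} B.~Klartag and O.~Ordentlich. The strong data processing inequality under the heat flow. arXiv:2406.03427.
\bibitem{Latala} R.~Lata{\l}a. Estimates of moments and tails of Gaussian chaoses. \emph{Ann. Probab.} 34 (2006).
\bibitem{LNP} M.~Ledoux, I.~Nourdin and G.~Peccati. Stein's method, logarithmic Sobolev and transport inequalities. \emph{Geom. Funct. Anal.} 25 (2015).
\bibitem{Ling} Z.~Ling. The multivariate Berry--Esseen theorem with an absolute constant. arXiv:2611.02195.
\bibitem{OV} F.~Otto and C.~Villani. Generalization of an inequality by Talagrand and links with the logarithmic Sobolev inequality. \emph{J. Funct. Anal.} 173 (2000).
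\bibitem{Pisier} G.~Pisier. Probabilistic methods in the geometry of Banach spaces. In \emph{Probability and Analysis}, Lecture Notes in Math. 1206, Springer, 1986.
\bibitem{Rio} E.~Rio. Upper bounds for minimal distances in the central limit theorem. \emph{Ann. Inst. Henri Poincar\'e Probab. Stat.} 45 (2009).
\bibitem{Ruan} Y.~Ruan. Simultaneous coordinate-wise Wasserstein central limit theorem in high dimensions. arXiv:2611.33258.
\bibitem{Zaitsev} A.~Yu.~Zaitsev. The accuracy of strong Gaussian approximation for sums of independent random vectors. \emph{Russian Math. Surveys} 68 (2013).
\bibitem{Zhai} A.~Zhai. A high-dimensional CLT in $W_2$ distance with near optimal convergence rate. \emph{Probab. Theory Related Fields} 170 (2018).
\bibitem{Zhilova} M.~Zhilova. Sharp and explicit Berry--Esseen inequalities over convex sets. arXiv:2611.13106.
\end{thebibliography}

\end{document}
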